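\documentclass[11pt]{amsart}
\usepackage{enumerate,amsmath,amssymb,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\bfu{\mathbf{u}}
\def\bfi{\mathbf{i}}
\def\e{\varepsilon}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\out}{out}

\begin{document}

\title{Minimum codegree thresholds for tiling $k$-partite $k$-graphs are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $t_{k-1}(n,F)$ be the least minimum codegree that forces an $F$-factor in an $n$-vertex $k$-uniform hypergraph. K\"uhn and Osthus found an asymptotic formula for this threshold for every graph $F$, and Mycroft found one for complete $k$-partite $k$-graphs and for loose cycles. We show that there is no such formula for general $k$-partite $k$-graphs. There is an absolute constant $c>0$ such that, for every $k\ge3$ and every polynomial-time computable real $\alpha\in(0,c)$, one can construct a connected $k$-partite $k$-graph $F$ with $t_{k-1}(n,F)=(\alpha+o(1))n$. Thus the coefficient can be algebraic of any degree or transcendental, and already for $3$-partite $3$-graphs it is undecidable whether it equals a certain fixed rational number. We also show that for $3$-partite $3$-graphs it never lies strictly between $1/3$ and $1/2$.
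\end{abstract}

\maketitle

\section{Introduction}

A basic question of extremal graph theory asks how large the minimum degree of a graph must be before its vertices can be partitioned into copies of a fixed graph $F$. Hajnal and Szemer\'edi \cite{HaSz} answered it for cliques. K\"uhn and Osthus \cite{KO} answered it for every $F$, up to an additive constant. Their threshold is a rational multiple of the number of vertices, and the coefficient can be read off from the optimal colourings of $F$.

Much effort has gone into the search for a hypergraph version of this theorem. A \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices. The \emph{neighbourhood} $N(S)$ of a $(k-1)$-set $S$ in a $k$-graph $H$ consists of the vertices that complete $S$ to an edge, and the \emph{minimum codegree} $\delta_{k-1}(H)$ is the least size of a neighbourhood. An \emph{$F$-factor} is a collection of vertex-disjoint copies of $F$ covering $V(H)$. For $n$ divisible by $|V(F)|$, we write $t_{k-1}(n,F)$ for the least $t$ such that $\delta_{k-1}(H)\ge t$ forces an $F$-factor in every $n$-vertex $k$-graph $H$.

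The class on which a complete answer has seemed most likely is that of \emph{$k$-partite} $k$-graphs, whose vertices can be split into $k$ classes that each meet every edge once. These have Tur\'an density zero \cite{Er}, so finding a single copy of $F$ is no obstacle. For a single edge, R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS09} found the exact threshold, which is close to $n/2$. Let $\sigma(F)$ be the least proportion of $V(F)$ taken by a class, over all $k$-partitions of $F$. Mycroft \cite{My} proved that if $F$ is complete $k$-partite, then $t_{k-1}(n,F)/n$ tends to $1/2$, to $\sigma(F)$, or to $\max\{\sigma(F),1/p\}$ for a prime $p$, according to the arithmetic of the class sizes. He proved upper bounds of the same form for every $k$-partite $F$.

These bounds are not always tight. For the loose triangle $C_6^3$, with edges $123$, $345$ and $561$, they give $n/2+o(n)$. The true value is $n/3+o(n)$ by \cite{My}, and is exactly $n/3$ for large $n$ by a theorem of Gao and Han \cite{GH}. Gao, Han and Zhao \cite{GHZ} sharpened the error terms for complete $k$-partite $k$-graphs and loose cycles. Lang \cite{La} reduced general tiling problems to separate questions about space, divisibility and covering. The asymptotic value of $t_{k-1}(n,F)$ for an arbitrary $k$-partite $F$ was left open in \cite{My}.

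We show that this problem has no algorithmic solution. A real number $\alpha$ is \emph{polynomial-time computable} if some algorithm, given $s$, finds a rational number within $2^{-s}$ of $\alpha$ in time polynomial in $s$. A \emph{description} of $\alpha$ is such an algorithm together with a polynomial that bounds its running time.

\begin{theorem}[Main result]\label{main}
There is an absolute constant $c>0$ with the following property. For every $k\ge3$ and every polynomial-time computable $\alpha\in(0,c)$, there is a connected $k$-partite $k$-graph $F$ such that
\[
t_{k-1}(n,F)=(\alpha+o(1))n.
\]
Moreover, $F$ can be computed from $k$ and a description of $\alpha$.
\end{theorem}

The theorem applies to every algebraic number in $(0,c)$, and to transcendental numbers such as the small positive rational multiples of $\pi$. For vertex degree an irrational threshold was found by Han, Zang and Zhao \cite{HZZ}, but we know of no earlier irrational codegree tiling threshold.

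\begin{corollary}\label{undec}
Fix $k\ge3$ and a rational $\alpha_0\in(0,c)$. No algorithm decides, given a connected $k$-partite $k$-graph $F$, whether $t_{k-1}(n,F)=(\alpha_0+o(1))n$. Nor does any algorithm decide whether $t_{k-1}(n,F)/n$ tends to a rational number.
\end{corollary}

All the coefficients in question are at most $1/2$ by \cite{My}, but Theorem~\ref{main} fails for $c=1/2$. Indeed, for $k=3$ the top of the range has a simple structure, and $C_6^3$ attains the second largest value. Call a set $S\subseteq V(F)$ \emph{even} if it meets every edge in an even number of vertices.

\begin{theorem}\label{gap}
Let $F$ be a $3$-partite $3$-graph with at least one edge. If the sizes of the even sets of $F$ have a common divisor greater than $1$, then $t_2(n,F)=(1/2+o(1))n$. Otherwise $t_2(n,F)\le(1/3+o(1))n$.
\end{theorem}

The first assertion is due to Mycroft \cite[Theorem 1.1 and Proposition 2.1]{My}. We prove the second.

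The closest earlier results of the kind of Theorem~\ref{main} concern densities. Hatami and Norine \cite{HN} proved that linear inequalities between graph homomorphism densities are undecidable. Li and Liu \cite{LL} recently proved undecidability for Tur\'an densities of finite families of hypergraphs. Gao, Pikhurko, Rong and Sun \cite{GPRS} realized every rational number in $[0,1)$ as the codegree Tur\'an density of a finite family, and Xiao and Yang \cite{XY} obtained irrational algebraic values. In our setting there is a single $k$-graph, its Tur\'an densities vanish, and every dense host contains many copies of it. We therefore place the computation inside a divisibility barrier, in the sense of Keevash and Mycroft \cite{KM}.

Several known ideas enter the proof. The upper bound uses the absorbing method \cite{RRS06} in the lattice-based form developed by Han \cite{Han} and applied in \cite{GH}. We combine it with sampling of bounded subgraphs, as in \cite{MZ,La}. Our main gadget plays the role of the signal senders of Burr, Erd\H os and Lov\'asz \cite{BEL}. Bounding the codegree by forbidding common neighbours appears in \cite{GPRS}. Forcing an infinite hierarchy of sets by finitely many constraints is familiar from finitely forcible graphons \cite{CKM}, and checking a computation by local rules is familiar from the domino problem \cite{Be}.

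\section{Proof of Theorem~\ref{main}}

The theorem follows from two lemmas. The first replaces the tiling problem by a question about homomorphisms, that is, vertex maps which send each edge onto an edge. For $x\in V(G)$, let $\bfu_x\in\Z^{V(G)}$ be the corresponding unit vector. The \emph{index vector} of a homomorphism $\phi:F\to G$ is $\bfi(\phi)=\sum_{v\in V(F)}\bfu_{\phi(v)}$. Let $L_F(G)$ be the additive group generated by all these vectors.

We call a $k$-graph $G$ an \emph{$\alpha$-sample} if its vertex set is partitioned into parts $V_1,\dots,V_k$ of a common size $s\ge k$, and every $(k-1)$-subset of $V(G)$ has more than $\alpha s$ neighbours in each part. Since $k\ge3$, any two vertices of an $\alpha$-sample lie in a common edge.

\begin{lemma}[Absorbing]\label{lem:abs}
Let $F$ be a $k$-partite $k$-graph with at least one edge and let $\alpha\ge\sigma(F)$. Suppose that $\bfu_x-\bfu_y\in L_F(G)$ for every $\alpha$-sample $G$ and all $x,y\in V_1$. Then $t_{k-1}(n,F)\le(\alpha+o(1))n$.
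\end{lemma}

The second lemma is the main step. It gives a gadget that can join any two vertices above density $\alpha$, but preserves a nontrivial colouring in some host just below it.

\begin{lemma}[Sender]\label{lem:send}
There is an absolute constant $c>0$ with the following property. Given $k\ge3$ and a description of $\alpha\in(0,c)$, one can compute a connected $k$-partite $k$-graph $J$, with distinct vertices $p,q$ in its first class, such that the following hold.
\begin{enumerate}[(i)]
\item For every $\alpha$-sample $G$ and all $x,y\in V_1$, some homomorphism $J\to G$ sends $p$ to $x$ and $q$ to $y$.
\item For every large $n$ there are an $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge(\alpha-o(1))n$ and a map $g:V(H)\to\Z_{17}$ such that $g$ sums to zero on every edge, $|g^{-1}(0)|$ is odd, and $g(\phi(p))=g(\phi(q))$ for every homomorphism $\phi:J\to H$.
\end{enumerate}
\end{lemma}

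\begin{proof}[Proof of Theorem~\ref{main}]
Take $J$ from Lemma~\ref{lem:send}. Form $J'$ by adding an edge $\{p,w_2,\dots,w_k\}$, where $w_i$ is a new vertex in the $i$th class. Let $F$ be the blow-up of $J'$ in which $p$ and $q$ remain single vertices, $w_2$ has $2h+2$ clones, $w_3$ has $2h$ clones, and every other vertex has two clones. The first class of $F$ does not depend on $h$, so we can compute an $h$ for which $\sigma(F)\le\alpha$. Clearly $F$ is connected.

Consider a copy of $F$ in the $k$-graph $H$ of (ii). Two clones of the same vertex complete a common $(k-1)$-set to edges, so they have the same value of $g$. So do $p$ and $q$, because $F$ contains $J$. Hence the copy meets $g^{-1}(0)$ in an even number of vertices. As $|g^{-1}(0)|$ is odd, $H$ has no $F$-factor. This proves the lower bound.

For the upper bound, let $G$ be an $\alpha$-sample. Given distinct $a,b\in V(G)$, collapse $F$ onto an edge containing them, with the second class sent to $a$ and the third to $b$. Exchanging the images of the clones of $w_2$ and $w_3$ gives another homomorphism. The two index vectors differ by $2(\bfu_a-\bfu_b)$. Thus $2\mathbf z\in L_F(G)$ for every integer vector $\mathbf z$ with coordinate sum zero.

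Now let $x,y\in V_1$. The homomorphism in (i) extends to $J'$, and gives a homomorphism $\phi:F\to G$ that is constant on each set of clones. Let $\phi'$ collapse $F$ onto an edge, with the first class sent to $x$. Then $\bfi(\phi')-\bfi(\phi)=\bfu_x-\bfu_y+2\mathbf z$ for an integer vector $\mathbf z$ with coordinate sum zero. So $\bfu_x-\bfu_y\in L_F(G)$, and Lemma~\ref{lem:abs} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{undec}]
Given a Turing machine, put $\alpha=\alpha_0$ if it never halts on the empty input, and $\alpha=(1-2^{-T-1/2})\alpha_0$ if it halts at step $T$. To approximate $\alpha$ within $2^{-s}$ it suffices to simulate $s$ steps and to approximate $\sqrt2$. So a description of $\alpha$, and hence the $k$-graph $F$ of Theorem~\ref{main}, can be computed from the machine. If the machine halts then $\alpha$ is irrational. Either algorithm would therefore solve the halting problem.
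\end{proof}

Section 3 contains the proof of Lemma~\ref{lem:abs}. In Section 4 we deduce Lemma~\ref{lem:send} from a lemma about matrices, which is proved in Section 5. Theorem~\ref{gap} is proved in Section 6, and Section 7 lists some open problems.

\medskip
\noindent\textbf{Notations.}
We always assume $k\ge3$. We write $[s]=\{1,\dots,s\}$ and $|F|=|V(F)|$. A \emph{blow-up} replaces each vertex by a set of \emph{clones} and each edge by the complete $k$-partite $k$-graph on the corresponding sets. To \emph{collapse} a $k$-partite $k$-graph onto an edge is to send its $k$ classes to the $k$ vertices of that edge. A set is \emph{crossing} if it has at most one vertex in each class.

\section{Proof of the Absorbing Lemma}

A set $S\subseteq V(H)\setminus\{x,y\}$ is \emph{reachable} for $x$ and $y$ if $H[S\cup\{x\}]$ and $H[S\cup\{y\}]$ both have $F$-factors. We need two known results, the first of which we state without its explicit constants.

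\begin{lemma}[\cite{LM}, Lemma 1.1]\label{lem:LM}
Given $F$, an integer $i\ge1$ and $\eta,\e>0$, there is $\eta'>0$ such that the following holds for large $n$. Suppose that every two vertices of an $n$-vertex $k$-graph $H$ have at least $\eta n^{i|F|-1}$ reachable sets of size $i|F|-1$. Then there is $W\subseteq V(H)$, of size at most $\e n$ and divisible by $|F|$, such that $H[U\cup W]$ has an $F$-factor whenever $U\subseteq V(H)\setminus W$ has size at most $\eta'n$ and divisible by $|F|$.
\end{lemma}

\begin{theorem}[\cite{My}, Theorem 1.5]\label{thm:My}
For every $k$-partite $k$-graph $F$ with at least one edge there is a constant $C$ with the following property. If $\e>0$ and $n$ is large, then every $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge(\sigma(F)+\e)n$ has vertex-disjoint copies of $F$ covering all but at most $C$ vertices.
\end{theorem}

We also use supersaturation \cite{Er,ES} in the following form. For fixed $\ell$ and $h$, a set of $\Omega(n^\ell)$ ordered $\ell$-tuples from an $n$-set contains $A_1\times\dots\times A_\ell$ for $\Omega(n^{\ell h})$ choices of pairwise disjoint $h$-sets $A_1,\dots,A_\ell$.

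\begin{proof}[Proof of Lemma~\ref{lem:abs}]
Fix $\e>0$, and then choose in turn large integers $s$, $i$, $h$ and $n$, with $n$ divisible by $|F|$. Let $H$ be an $n$-vertex $k$-graph with $\delta_{k-1}(H)\ge(\alpha+2\e)n$, and let $x,y$ be distinct vertices. The implicit constants below do not depend on $H$, $x$ or $y$.

Choose a random sequence of $ks$ distinct vertices other than $x,y$, and cut it into $k$ parts of size $s$. By Hoeffding's inequality and a union bound, with probability at least $1/2$ every $(k-1)$-set formed from these vertices and $x,y$ has more than $\alpha s$ neighbours in each part. Thus $\Omega(n^{ks})$ such sequences induce the same labelled $k$-graph $G^+$ on $[ks]\cup\{x,y\}$. Note that $G=G^+-\{x,y\}$ is an $\alpha$-sample. Let $G^*$ be the blow-up of $G^+$ in which every vertex of $G$ has $h$ clones and $x,y$ remain single. By supersaturation, there are $\Omega(n^{ksh})$ embeddings of $G^*$ in $H$ that fix $x$ and $y$.

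We find a reachable set in $G^*$. Choose a $(k-1)$-set in $G$ that forms an edge with $x$, and let $x'\in V_1$ be another of its neighbours. Choose $y'\in V_1$ in the same way. By assumption $\bfu_{x'}-\bfu_{y'}=\mathbf a-\mathbf b$, where $\mathbf a$ and $\mathbf b$ are sums of index vectors. Take a set $S_0$ of clones in which the number of clones of each vertex is given by $\mathbf a+\bfu_{y'}=\mathbf b+\bfu_{x'}$. It contains clones $x''$ of $x'$ and $y''$ of $y'$, and both $S_0\setminus\{x''\}$ and $S_0\setminus\{y''\}$ span $F$-factors.

By the choice of $x'$, the vertex $x$ and the clones of $x'$ form one class of a large complete $k$-partite subgraph of $G^*$. So there is a set $S_x$ of $|F|-1$ unused clones that spans a copy of $F$ with either of $x,x''$. Choose $S_y$ likewise for $y,y''$, and put $S=S_0\cup S_x\cup S_y$. The sets
\[
S_x\cup\{x\},\qquad S_y\cup\{y''\},\qquad S_0\setminus\{y''\}
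\]
show that $S\cup\{x\}$ spans an $F$-factor. By symmetry so does $S\cup\{y\}$. There are finitely many possibilities for $G^+$, so by adding further copies of $F$ we may assume that $|S|=i|F|-1$.

Each subset of $V(H)$ is the image of $S$ under $O(n^{ksh-|S|})$ embeddings. Hence $x$ and $y$ have $\Omega(n^{i|F|-1})$ reachable sets of size $i|F|-1$. Take $W$ from Lemma~\ref{lem:LM}, and apply Theorem~\ref{thm:My} to $H-W$. The set $U$ of uncovered vertices has bounded size, divisible by $|F|$. So $H[U\cup W]$ has an $F$-factor, which completes an $F$-factor of $H$.
\end{proof}

\section{Proof of the Sender Lemma}

\subsection{Preliminaries and outline}

The usual divisibility barrier gives each vertex an element of a finite abelian group and takes the zero-sum $k$-sets as edges. We start with the group $\Z_{17}\times\Z_r\times\Z_m$ and make two changes. First, we alter the required sum on some edges. As a result, once two vertices differ in the first coordinate, every element of the group has to occur. Second, we replace some of the equations by matrices that must obey finitely many local rules. These rules compute $\alpha$ and force some parts to be larger than the others by a prescribed amount. The resulting structure exists at codegree $(\alpha-o(1))n$. At higher density it is ruled out by a subgraph of bounded size, and $J$ is assembled from all such subgraphs.

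A \emph{matrix} over $\Z_m$ consists of disjoint finite sets $X$ of rows and $Y$ of columns, a \emph{label} $a(z)\in\Z_m$ for each $z\in X\cup Y$, and a \emph{symbol} $f(x,y)\in\Z_m$ for each $(x,y)\in X\times Y$. Any two maps $X'\to X$ and $Y'\to Y$ define by composition a matrix on $X',Y'$, which we call a \emph{pullback}. Given $\Psi\subseteq\Z_m^3$, a row $x$ is \emph{flagged} if $(a(x),a(y),f(x,y))\in\Psi$ for some column $y$.

\begin{lemma}[Matrices]\label{lem:mat}
There is an absolute constant $m\ge4$, a power of $2$, with the following property. From a description of $\gamma\in[0,1]$ one can compute a set $\Psi\subseteq\Z_m^3$, an integer $N_0$, and an algorithm that declares certain matrices over $\Z_m$ to be \emph{legal}, such that the following hold.
\begin{enumerate}[(a)]
\item Pullbacks of legal matrices are legal. A matrix is legal if all its submatrices with at most $N_0$ rows and at most $N_0$ columns are legal.
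\item There are a probability space $\Omega$, an event $E$ of probability $\gamma$, and measurable maps $a:\Omega\to\Z_m$ and $f:\Omega^2\to\Z_m$ such that $a$, $f(\omega,\cdot)$ and $f(\cdot,\omega)$ are uniformly distributed for every $\omega$. Every matrix obtained by assigning elements of $\Omega$ to the rows and columns is legal, and its flagged rows have their elements in $E$.
\item Let $d>0$ and $\eta\ge0$. Suppose that a legal matrix has $|X|,|Y|\le(m+\eta)d$, that every label occurs at least $d$ times in each of $X$ and $Y$, and that every symbol occurs at least $d$ times in each row and each column. Then at least $(\gamma m-108\eta)d$ rows are flagged.
\end{enumerate}
\end{lemma}

It is important that the error in (c) is linear in $\eta$, with a constant independent of $\gamma$. We postpone the proof to Section 5.

Put $M=35m$, $K=110M$ and $c=1/(100Km)$, and let $\alpha\in(0,c)$ be given by a description. Since $M\ge34m+2$, an approximation of $1/\alpha$ within $1$ lets us find an odd integer $r$ such that
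\begin{equation}\label{eq:alpha}
1/\alpha=17rm+M\beta\quad\text{for some }\beta\in[0,1].
\end{equation}
Then $r>4K$. We can compute a description of $\gamma=(1+\beta)/m$, and we apply Lemma~\ref{lem:mat} to this number.

\subsection{Markings}

A \emph{cell} is an element of $\Z_{17}\times\Z_r$, and its first coordinate is its \emph{position}. For $t\in[K]$ let $j(t)=\lceil t/110\rceil\in[M]$. For $t\in[K]$ and $j\in[M]$, define the cells
\[
X_t=(2,t),\quad Y_t=(3,t),\quad O_j=(3,2K+j),\quad Z_t=-X_t-Y_t,\quad Z'_t=-X_t-O_{j(t)}.
\]
They are all distinct because $r>4K$. The triples $(X_t,Y_t,Z_t)$ and $(X_t,O_{j(t)},Z'_t)$ are called \emph{ties}.

Suppose that each vertex $v$ of a $k$-graph has a cell $\chi(v)$. A $k$-set $e$ is \emph{special} if its cells are the three cells of a tie and $k-3$ copies of $(0,0)$. The positions of a special set form the multiset $\{2,3,-5,0,\dots,0\}$. In particular, no special set has a vertex of position $1$. Put $\tau(e)=1$ if the positions of $e$ form the multiset $\{3,4,-7,0,\dots,0\}$, and $\tau(e)=0$ otherwise.

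A \emph{marking} of a $k$-graph gives each vertex $v$ a cell $\chi(v)$ and a label $a(v)\in\Z_m$. It also gives a symbol $f(x,y)\in\Z_m$ to each pair for which $\chi(x),\chi(y)$ are the first two cells of a tie. These values must satisfy the following conditions.
\begin{itemize}
\item[(M1)] Every edge $e$ has $\sum_{v\in e}\chi(v)=(0,\tau(e))$.
\item[(M2)] Every edge $e$ that is not special has $\sum_{v\in e}a(v)=\tau(e)$.
\item[(M3)] If $e$ is a special edge and $x,y\in e$ lie in the first two cells of its tie, then $\sum_{v\in e\setminus\{x,y\}}a(v)=f(x,y)$.
\item[(M4)] For each $t$, the matrix with rows $\chi^{-1}(X_t)$ and columns $\chi^{-1}(Y_t)$ is legal.
\item[(M5)] If $x$ is a flagged row of that matrix, $\chi(y)=O_{j(t)}$ and $f(x,y)=0$, then $a(y)=0$.
\end{itemize}

The \emph{type} of $v$ is $(\chi(v),a(v))\in\Z_{17}\times\Z_r\times\Z_m$. The cells of $k-1$ vertices of an edge determine the position of the last vertex, hence $\tau$, and hence its cell. If the edge is not special, then their types determine its type. By Lemma~\ref{lem:mat}(a), composing a marking with a homomorphism gives a marking. In particular, markings restrict to subgraphs.

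\subsection{Lemmas}

We begin with the extremal example.

\begin{lemma}\label{lem:host}
For large $n$ there is an $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge(\alpha-o(1))n$ that has a marking in which an odd number of vertices have position $0$.
\end{lemma}

\begin{proof}
In this proof sizes are measured in units of $\alpha n$, and errors $o(n)$ are ignored. By \eqref{eq:alpha} we can distribute the vertices so that each cell $O_j$ has size $m+\beta$, every other cell has size $m$, and the number of vertices of position $0$ is odd.

Give each vertex $v$ in a cell $X_t$ or $Y_t$ an independent random element $\omega_v\in\Omega$. Define the labels of these vertices, and the symbols between $X_t$ and $Y_t$, by Lemma~\ref{lem:mat}(b). In $O_j$, choose the labels independently, taking $0$ with probability $(1+\beta)/(m+\beta)$ and each other value with probability $1/(m+\beta)$. In the remaining cells, choose them independently and uniformly. Finally, for $x$ in $X_t$ and $y$ in $O_{j(t)}$, independently put $f(x,y)=0$ with probability
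\[
\begin{cases}
1/(1+\beta)&\text{if $\omega_x\in E$ and $a(y)=0$,}\\
1/(m-1-\beta)&\text{if $\omega_x\notin E$ and $a(y)\ne0$,}\\
0&\text{otherwise,}
\end{cases}
\]
and let the nonzero values be equally likely. Conditions (M4) and (M5) hold. Let $H$ consist of all $k$-sets that satisfy (M1)--(M3).

Consider the matrix between $X_t$ and $O_{j(t)}$. The rows with $\omega_x\in E$ have expected size $\gamma m=1+\beta$. So, given the label of a column, its zeros have expected size $1$. Given $\omega_x$, the zeros in row $x$ have expected size $1$ or $(m-1)/(m-1-\beta)$, and both numbers lie in $[1,1+\beta]$. Columns have length $m$ and rows have length $m+\beta$, so every symbol has expected size at least $1$ in every row and column. The same holds between $X_t$ and $Y_t$ by Lemma~\ref{lem:mat}(b). By Chernoff's bound we can fix an outcome in which every label occurs at least $(\alpha-o(1))n$ times in every cell, and every symbol occurs that often in every row and column of these matrices.

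Let $S$ be a $(k-1)$-set. Condition (M1) prescribes the cell of its neighbours. If the resulting $k$-sets are special and this cell is one of the first two in the tie, then (M3) prescribes a symbol in one row or column. In every other case (M2) or (M3) prescribes a label. Thus $|N(S)|\ge(\alpha-o(1))n$.
\end{proof}

The next lemma explains the purpose of $\tau$. Write $A=\Z_r\times\Z_m$. This group is generated by $\mathbf 1=(1,1)$, since $r$ is odd and $m$ is a power of $2$. Call a $k$-tuple of positions \emph{ordinary} if it sums to zero and is not a permutation of $(2,3,-5,0,\dots,0)$.

\begin{lemma}\label{lem:gen}
Let $T_1,\dots,T_k\subseteq\Z_{17}\times A$ be nonempty, and suppose that two different positions occur in $T_1$. Suppose that any choice of elements from $k-1$ of these sets can be completed by an element of the remaining set so that the positions sum to zero and, if they form an ordinary tuple, the $A$-coordinates sum to $\tau\mathbf 1$. Then $T_i=\Z_{17}\times A$ for all $i$.
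\end{lemma}

\begin{proof}
We use the following observation twice. Let $S_1,\dots,S_k$ be nonempty subsets of a finite abelian group such that $b-\sum_{j\ne i}S_j\subseteq S_i$ for all $i$ and some fixed $b$. Then they are cosets of one subgroup. Indeed, they have equal sizes, and $|S_i+S_j|=|S_i|$ for $i\ne j$ because $k\ge3$. So the stabilizer of $S_i$ contains $S_j-S_j$. It has at most $|S_i|$ elements, and hence both $S_i$ and $S_j$ are cosets of it.

Applied to the sets of positions, the observation shows that every position occurs in every $T_i$, as $17$ is prime. Thus all sets $S(i,g)=\{z\in A:(g,z)\in T_i\}$ are nonempty. For an ordinary tuple $(g_1,\dots,g_k)$, the sets $S(i,g_i)$ are cosets of one subgroup. For any $i\ne i'$ and any $g$, some ordinary tuple has $g_i=g$ and $g_{i'}=1$. So all the sets $S(i,g)$ are cosets of the same subgroup $A_0$, and every ordinary tuple satisfies $\sum_iS(i,g_i)=\tau\mathbf 1$ in $A/A_0$.

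Extend the following triples by zeros to obtain six ordinary tuples:
\[
\begin{array}{ccc}
(3,4,-7),&(2,6,-8),&(1,5,-6),\\
(1,6,-7),&(3,5,-8),&(2,4,-6).
\end{array}
\]
In each coordinate the two rows use the same three positions, and only the first tuple has $\tau=1$. Subtracting the equations of the second row from those of the first gives $\mathbf 1\in A_0$. Hence $A_0=A$.
\end{proof}

We now show that Lemma~\ref{lem:host} is best possible, and that this is witnessed on a bounded set.

\begin{lemma}\label{lem:force}
One can compute an integer $N$ with the following property. Let $G$ be a $k$-partite $k$-graph with classes $V_1,\dots,V_k$ of size $s$, in which every crossing $(k-1)$-set has more than $\alpha s$ neighbours. Then any distinct $p,q\in V_1$ lie in a set $W$ of at most $N$ vertices such that every marking of $G[W]$ gives $p$ and $q$ the same position.
\end{lemma}

\begin{proof}
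Let $d>\alpha s$ be the least number of neighbours of a crossing $(k-1)$-set. Take a maximal family $\mathcal S$ of crossing $(k-1)$-sets with pairwise disjoint neighbourhoods, so that $|\mathcal S|<k/\alpha$. Let $B_0$ consist of $p$, $q$, one vertex from each other class, and the vertices of the members of $\mathcal S$. Obtain $B_{\ell+1}$ from $B_\ell$ by adding one neighbour of each crossing $(k-1)$-subset of $B_\ell$. Put $B=B_{17krm}$. We can compute a bound $b_0\ge|B|$ that does not depend on $G$. Let
\[
N_1=4k(N_0+k)^2\quad\text{and}\quad N=b_0+(17rm)^{b_0}N_1,
\]
and suppose that the conclusion fails for this $N$.

Call an assignment of types to $B$ \emph{extendable} if it extends to a marking of $G[B\cup W]$ for every $W$ with $|W|\le N_1$. For each assignment that is not extendable, choose a set $W$ that shows this. The union of $B$ and these sets has at most $N$ vertices, so it has a marking in which $p$ and $q$ have different positions. The types that this marking gives to $B$ form an extendable assignment. Fix them, and call a marking \emph{admissible} if it gives $B$ these types.

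For $i\in[k]$, let $T_i^\ell$ be the set of types in $B_\ell\cap V_i$. These sets grow with $\ell$ and have total size at most $17krm$. So for some $\ell<17krm$ we have $T_i^\ell=T_i^{\ell+1}$ for all $i$. By (M1) and (M2), Lemma~\ref{lem:gen} applies to these sets. Hence every type occurs in every $B\cap V_i$.

Say that a cell, label or symbol is \emph{certified} if there is a set $W$ of at most $4k$ vertices such that it is defined, with the same value, in all admissible markings of $G[B\cup W]$. Taking unions of such sets and using extendability, we get the following.

\smallskip
\noindent$(\dagger)$ Any $(N_0+k)^2$ certified values occur together in one admissible marking.
\smallskip

In particular, a certified value does not depend on the choice of $W$.

The cell of every vertex $v$ is certified. To see this, take an edge $e\ni v$. By maximality, $e\setminus\{v\}$ has a common neighbour $w$ with some $S\in\mathcal S$. In an admissible marking of $G[B\cup e\cup\{w\}]$ we have $\chi(v)=\chi(w)$, and $\chi(w)$ is determined by $S\subseteq B$. By $(\dagger)$, the certified cells satisfy (M1) on every edge of $G$. Let $V_i(C)$ be the set of vertices of $V_i$ with certified cell $C$, and define its \emph{excess} by
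\[
\exc_i(C)=|V_i(C)|/d-m.
\]

\begin{claim}\label{clm:label}
Every $b\in\Z_m$ is the certified label of at least $d$ vertices of $V_i(C)$. In particular, $\exc_i(C)\ge0$. If $\exc_i(C)<1$, then all labels in $V_i(C)$ are certified.
\end{claim}

\begin{proof}
All types occur in each class of $B$, and $k\ge3$. So there is a crossing $(k-1)$-set $S_b\subseteq B\setminus V_i$ that has a vertex of position $1$ and whose types, together with $(C,b)$, satisfy (M1) and (M2). No edge containing $S_b$ is special. Thus every vertex of $N(S_b)$ has certified type $(C,b)$. These $m$ neighbourhoods are disjoint, and each has at least $d$ vertices.

Suppose that $\exc_i(C)<1$ and $v\in V_i(C)$. Choose an edge $e$ containing $v$ and a vertex of $B\setminus V_i$ of position $1$. The set $N(e\setminus\{v\})$ lies in $V_i(C)$ and has at least $d$ vertices, so it meets some $N(S_b)$ in a vertex $w$. In every admissible marking of $G[B\cup e\cup\{w\}]$, condition (M2) gives $a(v)=a(w)=b$.
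\end{proof}

So far each certificate has used at most $k+1$ vertices. Fix a cyclic shift $(i_1,i_2,i_3)$ of $(1,2,3)$.

\begin{claim}\label{clm:symbol}
Let $(C_1,C_2,C_3)$ be a tie with $\exc_{i_3}(C_3)<1$. Then all symbols on $V_{i_1}(C_1)\times V_{i_2}(C_2)$ are certified, and each element of $\Z_m$ occurs at least $d$ times in each row and each column.
\end{claim}

\begin{proof}
Let $U\subseteq B$ contain one vertex of type $(0,0,0)$ from each of $V_4,\dots,V_k$. Given $x\in V_{i_1}(C_1)$ and $y\in V_{i_2}(C_2)$, choose a neighbour $z$ of $U\cup\{x,y\}$. It lies in $V_{i_3}(C_3)$, so its label is certified. By (M3), $f(x,y)=a(z)$ is certified, using at most $3(k+1)\le4k$ vertices.

Given $b\in\Z_m$, choose $z\in B\cap V_{i_3}$ of type $(C_3,b)$. Each of the at least $d$ neighbours $y$ of $U\cup\{x,z\}$ lies in $V_{i_2}(C_2)$ and has $f(x,y)=b$. The same argument works for columns.
\end{proof}

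For $t\in[K]$, put $\eta_t=\exc_{i_1}(X_t)+\exc_{i_2}(Y_t)+\exc_{i_3}(Z_t)+\exc_{i_3}(Z'_t)$. We claim that, for every $j\in[M]$,
\begin{equation}\label{eq:module}
\exc_{i_2}(O_j)+\sum_{t:\,j(t)=j}\eta_t\ge\beta.
\end{equation}
We may assume that every excess in this sum is less than $1$. Among the $110$ indices with $j(t)=j$, choose $t$ with $\eta=\eta_t$ least. Write $X=V_{i_1}(X_t)$, $Y=V_{i_2}(Y_t)$ and $O=V_{i_2}(O_j)$. By Claims~\ref{clm:label} and~\ref{clm:symbol}, the certified values define matrices on $X\times Y$ and on $X\times O$. By $(\dagger)$ and Lemma~\ref{lem:mat}(a), the first matrix is legal, and (M5) holds. Lemma~\ref{lem:mat}(c) now gives at least $(1+\beta-108\eta)d$ flagged rows.

In the matrix on $X\times O$, each of these rows has at least $d$ zeros, all of them in columns of label $0$. Each column has at most $|X|-(m-1)d\le(1+\eta)d$ zeros. So the number of columns of label $0$ is at least
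\[
\frac{1+\beta-108\eta}{1+\eta}\,d\ge(1+\beta-110\eta)d.
\]
Every other label occurs at least $d$ times in $O$. Thus $\exc_{i_2}(O_j)\ge\beta-110\eta$, which proves \eqref{eq:module}.

Sum \eqref{eq:module} over all $j$ and over the three cyclic shifts. No term $\exc_i(C)$ is used twice, and all such terms are nonnegative. Therefore
\[
3M\beta\le\sum_{i=1}^3\sum_C\exc_i(C)=3(s/d-17rm).
\]
By \eqref{eq:alpha} this says that $d\le\alpha s$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:send}}

Consider the $k$-partite $k$-graphs on at most $N$ vertices, with ordered classes and an ordered pair of distinct roots in the first class, in which every marking gives the two roots the same position. List them up to isomorphism as $J_1,\dots,J_\ell$, where $J_i$ has roots $p_i,q_i$. The list can be computed by exhaustive search. It is not empty, since it contains two edges sharing $k-1$ vertices.

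Take disjoint copies of the $J_i$, identify $q_i$ with $p_{i+1}$ for $i<\ell$, and put $p=p_1$ and $q=q_\ell$. Next, join each vertex $w\ne p$ to $p$ by two edges that meet in exactly one vertex, one containing $w$ and the other containing $p$, with all their other vertices new. We put the common vertex in a class containing neither $w$ nor $p$. The result $J$ is then connected and $k$-partite.

For (i), if $x=y$ we collapse $J$ onto an edge. Otherwise apply Lemma~\ref{lem:force} to the crossing edges of $G$. It gives a copy of some $J_i$ with roots $x,y$. Collapse $J_1,\dots,J_{i-1}$ onto an edge with the first class sent to $x$, and collapse $J_{i+1},\dots,J_\ell$ onto an edge with the first class sent to $y$. This map extends to the connecting edges, because any two vertices of $G$ lie in an edge.

For (ii), take $H$ from Lemma~\ref{lem:host} and let $g(v)$ be the position of $v$. A homomorphism $\phi:J\to H$ induces a marking of each $J_i$. Thus $g(\phi(p_i))=g(\phi(q_i))$ for all $i$, and so $g(\phi(p))=g(\phi(q))$. \qed

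\section{Proof of the Matrix Lemma}

Each row and column of the intended matrix has an index $i\ge1$, and the entry at indices $(i,j)$ records square $i$ of a Turing machine tape at time $j$. Index $i$ has probability of order $i^{-2}$. If the frequency conditions hold with error $\eta$, we can therefore still find all indices up to about $\eta^{-1/2}$. This leaves enough time to compute $\gamma$ within $O(\eta)$.

\subsection{The computation}

We write
\begin{equation}\label{eq:digits}
\gamma=\sum_{s\ge1}\gamma_s2^{-s-1},\qquad\gamma_s\in\{0,1,2\},
\end{equation}
where $\gamma_s$ is computable in time polynomial in $s$. To do so, put $\rho_1=\gamma$. Given $\rho_s\in[0,1]$, approximate it within $1/8$. Take $\gamma_s=0$ if the approximation is at most $3/8$, take $\gamma_s=2$ if it is at least $5/8$, and take $\gamma_s=1$ otherwise. Then $\rho_{s+1}=2\rho_s-\gamma_s/2$ again lies in $[0,1]$.

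Fix a universal Turing machine with polynomial slowdown, having a single one-way infinite tape with a write-once output track. We store the state of the head in the square that it scans. This gives a finite alphabet $\Sigma$ with a blank letter, transition maps $\Phi_0:\Sigma^2\to\Sigma$ and $\Phi:\Sigma^3\to\Sigma$, and a partial map $\out:\Sigma\to\{0,1,2\}$ that reads the output track. None of them depends on $\gamma$. After adding unused letters, we identify $\Sigma$ with a cyclic group whose order is a power of $2$.

Run the machine on a program that writes $\gamma_s$ on the output track of square $s$, for $s=1,2,\dots$ in turn. Let $Q_{i,j}\in\Sigma$ be the content of square $i\ge1$ at time $j\ge1$. The initial tape $(Q_{i,1})_{i\ge1}$ is a word without blanks, followed by blanks, and
\[
Q_{1,j+1}=\Phi_0(Q_{1,j},Q_{2,j}),\qquad Q_{i,j+1}=\Phi(Q_{i-1,j},Q_{i,j},Q_{i+1,j})\quad(i\ge2).
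\]
The value $\out(Q_{s,j})$ equals $\gamma_s$ whenever it is defined. It is defined for $j=P(s)$, where $P$ is a polynomial with positive integer coefficients. Choose $s_0$, greater than the length of the initial word, such that $s+P(s)\le2^{s/2}$ for all $s>s_0$. The word, $P$ and $s_0$ can be computed from the description of $\gamma$.

\subsection{Arrays}

We represent $\Z_4$ by $\{0,1,2,3\}$, and put $\Pi=\Z_4^4$ and $\Theta=\Z_2^3\times\Z_4\times\Sigma$. An \emph{array} has two disjoint finite sides $X$ and $Y$. Each element $w$ has a \emph{tag}
\[
\nu(w)=(\xi_0(w),\xi_1(w),\zeta_1(w),\zeta_2(w))\in\Pi.
\]
Each ordered pair $(z,w)$ of elements on opposite sides has nine entries
\[
\xi,\xi^+,\zeta,\zeta^+\in\Z_4,\qquad D,E,E^+\in\{0,1\},\qquad\Delta\in\Z_4,\qquad Q\in\Sigma,
\]
which we write as $\xi(z,w)$, $\xi^+(z,w)$ and so on. We group them into
\[
\pi(z,w)=(\xi+D,\ \xi^+,\ \zeta+E^+,\ \zeta^+)\in\Pi,\qquad\theta(z,w)=(D,E,E^+,\Delta,Q)\in\Theta.
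\]
Every pair in $\Pi\times\Theta$ comes from exactly one choice of the nine entries.

We first describe the intended arrays. A \emph{point} is a pair of sequences $(\xi_0,\xi_1,\dots)$ and $(\zeta_1,\zeta_2,\dots)$ over $\Z_4$ such that some $\xi_n$ lies in $\{2,3\}$. A random point has independent uniform digits. The \emph{index} of a point is $1$ if $\xi_0\ne1$. Otherwise it is the integer with binary expansion $\xi_0\xi_1\cdots\xi_{n-1}(\xi_n-2)$, where $n$ is least with $\xi_n\in\{2,3\}$.

For $i\ge1$ and $n=\lfloor\log_2i\rfloor$, let $D_i$ be the set of points for which $\xi_0\cdots\xi_n$ is the binary expansion of $i$. For $b\in\{0,1\}$ we have
\begin{equation}\label{eq:D}
D_i\cap\{\xi_{n+1}=b\}=D_{2i+b},\qquad D_i\cap\{\xi_{n+1}=2+b\}=\{\text{index}=2i+b\}.
\end{equation}
Let $E_i$ be the set of points for which the least $s\ge i$ with $\zeta_s\in\{0,1\}$ exists and satisfies $\zeta_s<\gamma_s$. Then
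\begin{equation}\label{eq:E}
E_i=\{\zeta_i<\gamma_i\}\cup\bigl(\{\zeta_i\ge2\}\cap E_{i+1}\bigr),
\end{equation}
and $E_1$ has probability $\gamma$ by \eqref{eq:digits}.

A \emph{standard array} is obtained by assigning a point to each element. The tags are the indicated digits of the points. If $z$ has index $i$, $w$ has index $j$ and $n=\lfloor\log_2i\rfloor$, then the entries of $(z,w)$ are
\begin{gather*}
\xi=\xi_{n+1}(w),\qquad\xi^+=\xi_{n+2}(w),\qquad\zeta=\zeta_i(w),\qquad\zeta^+=\zeta_{i+1}(w),\\
D=1_{D_i}(w),\qquad E=1_{E_i}(w),\qquad E^+=1_{E_{i+1}}(w),\qquad Q=Q_{i,j},
\end{gather*}
together with $\Delta=j-i$ if $j-i\in\{0,1\}$, and $\Delta=2$ otherwise.

In an arbitrary array, we call $z$ a \emph{root} if $\xi_0(z)\ne1$. For $b\in\{0,1\}$, we call $w$ a \emph{$b$-child} of $z$ if $D(z,w)=1$ and $\xi(z,w)=2+b$. We say that $z^+$ \emph{follows} $z$ if $\Delta(z,w)=0$ and $\Delta(w,z^+)=1$ for some $w$. Thus the children of $z$ are on the opposite side, while the elements that follow $z$ are on its own side. An element has \emph{rank} $s$ if it is the last term of a sequence $z_1,\dots,z_s$ in which $z_1$ is a root and each later term follows the previous one.

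An array is \emph{legal} if it satisfies the rules below. The variables range over all choices of elements, not necessarily distinct, for which the entries mentioned are defined.
\begin{itemize}
\item[(R1)] Let $z$ be a root. Then $\xi(z,w)=\xi_1(w)$ and $\zeta(z,w)=\zeta_1(w)$, and $D(z,w)=1$ exactly when $w$ is not a root. Also $\Delta(z,w)=0$ if $w$ is a root, and $\Delta(z,w)=1$ if $w$ is a $0$-child of $z$.
\item[(R2)] Let $\Delta(z,\bar z)=0$ and let $z'$ be a $b$-child of $z$. Then $\xi(z',w)=\xi^+(\bar z,w)$, and $D(z',w)=1$ exactly when $D(\bar z,w)=1$ and $\xi(\bar z,w)=b$.
\item[(R3)] Let $\Delta(z,w)=h\in\{0,1\}$, let $z'$ be a $b$-child of $z$, and let $w'$ be a $b'$-child of $w$. If the integer $2h+b'-b$ lies in $\{0,1\}$, then it equals $\Delta(z',w')$.
\item[(R4)] If $z^+$ follows $z$, then $\zeta(z^+,w)=\zeta^+(z,w)$ and $E(z^+,w)=E^+(z,w)$.
\item[(R5)] Let $w$ be a root. If $z$ has rank $s\le s_0$, then $Q(z,w)=Q_{s,1}$. If $Q(z,w)$ is blank and $z^+$ follows $z$, then $Q(z^+,w)$ is blank.
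\item[(R6)] Let $z^+$ follow $z$ and let $w^+$ follow $w$. If $z$ is a root, then $Q(z,w^+)=\Phi_0(Q(z,w),Q(z^+,w))$. If $z$ follows $z^-$, then $Q(z,w^+)=\Phi(Q(z^-,w),Q(z,w),Q(z^+,w))$.
\item[(R7)] Suppose that $z$ has rank $s\le s_0$ and $h=\gamma_s$, or that $h=\out(Q(z,w'))$ for some $w'$. Then $E(z,w)=1$ exactly when either $\zeta(z,w)<h$, or $\zeta(z,w)\ge2$ and $E^+(z,w)=1$.
\end{itemize}

In a standard array, roots have index $1$. If $z$ has index $i$, then its $b$-children have index $2i+b$ and the elements that follow it have index $i+1$. So an element of rank $s$ has index $s$. Together with \eqref{eq:D} and \eqref{eq:E}, this shows that standard arrays are legal.

An array with nonempty sides is \emph{$\eta$-balanced} if each of the following functions takes every value in $\Pi$ on a proportion at least $(1-\eta)/|\Pi|$ of its domain: the tag on $X$, the tag on $Y$, and $\pi(z,\cdot)$ for each element $z$.

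\begin{lemma}\label{lem:array}
Every legal $\eta$-balanced array has a root $y\in Y$ such that $E(y,x)=1$ for a proportion at least $\gamma-108\eta$ of the elements $x\in X$.
\end{lemma}

\begin{proof}
For $\eta\ge1$ we interpret the assertion as vacuous, and for $1/48\le\eta<1$ any root will do. The case $\eta=0$ follows by letting $\eta\to0$. So assume that $0<\eta<1/48$. Let $R\ge0$ be the largest integer with $48\eta2^R<1$, and put $T=\lfloor2^{R/2+1}\rfloor$. Then
\begin{equation}\label{eq:RT}
2^{-R}\le96\eta\qquad\text{and}\qquad12\eta T^2<1.
\end{equation}

Write $\mu$ for the uniform probability measure on either side. Call a function from a side to $\Z_4$ \emph{flat} if each of its four level sets has measure within $\eta$ of $1/4$. The coordinates of the tag and of each $\pi(z,\cdot)$ are flat. If $\psi$ and $\psi+1_S$ are both flat, then
\begin{equation}\label{eq:split}
\mu(S\cap\{\psi=h\})\ge\mu(S)/4-2\eta\quad\text{for all }h\in\Z_4.
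\end{equation}
Indeed, denote the left side by $\mu_h$. Then $\mu_{h-1}-\mu_h=\mu(\psi+1_S=h)-\mu(\psi=h)$ has absolute value at most $2\eta$, and so $\mu(S)\le4\mu_h+8\eta$.

\medskip
\noindent\textbf{Finding the indices.}
Choose roots $x_1\in X$ and $y_1\in Y$. We choose $x_j\in X$ and $y_j\in Y$ for $2\le j\le T$ so that $x_{2i+b}$ is a $b$-child of $y_i$ and $y_{2i+b}$ is a $b$-child of $x_i$. We maintain the following properties for $z\in\{x_i,y_i\}$ and $n=\lfloor\log_2i\rfloor$:
\begin{equation}\label{eq:ind}
\xi(z,\cdot)\text{ is flat},\qquad\mu(D(z,\cdot)=1)\ge4^{-n-1}-3\eta,\qquad\Delta(x_i,y_i)=\Delta(y_i,x_i)=0.
\end{equation}
They hold for $i=1$ by (R1). Suppose that they hold for $i$, and let $j=2i+b\le T$. The function $\xi(z,\cdot)+D(z,\cdot)$ is a coordinate of $\pi(z,\cdot)$, so it is flat. By \eqref{eq:split}, each of the four sets $\{D(z,\cdot)=1,\ \xi(z,\cdot)=h\}$ has measure at least
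\[
4^{-n-2}-3\eta\ge\frac1{4T^2}-3\eta>0,
\]
where we used $2^{n+1}\le j\le T$ and \eqref{eq:RT}. Taking $h=2+b$ gives the children $x_j$ and $y_j$. Taking $h=b$ and using (R2) gives the first two properties in \eqref{eq:ind} for $j$. The third follows from (R3).

\medskip
\noindent\textbf{Running the machine.}
We have $\Delta(x_i,y_{i+1})=\Delta(y_i,x_{i+1})=1$ for all $i<T$. For $i=1$ this is (R1). For $i\ge2$ it follows by induction from (R3), applied to the indices $\lfloor i/2\rfloor$ and $\lfloor(i+1)/2\rfloor$. Hence $x_{i+1}$ follows $x_i$ and $y_{i+1}$ follows $y_i$, and $x_i,y_i$ have rank $i$. By (R5), (R6) and induction on $j$,
\[
Q(y_i,x_j)=Q_{i,j}\quad\text{whenever }i+j\le T+1.
\]
Let $s\in[R]$. Then $s\le T$, and if $s>s_0$ we also have $s+P(s)\le T$. Thus (R7) applies to $z=y_s$ with $h=\gamma_s$.

\medskip
\noindent\textbf{Reading the output.}
For $s\in[R]$, put $e_s=\mu(E(y_s,\cdot)=1)$ and $e_s^+=\mu(E^+(y_s,\cdot)=1)$. The function $\zeta(y_s,\cdot)$ is flat, by (R1) if $s=1$ and by (R4) otherwise. So is $\zeta(y_s,\cdot)+E^+(y_s,\cdot)$. Now (R7) and \eqref{eq:split} give
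\[
e_s\ge\gamma_s/4+e_s^+/2-6\eta.
\]
By (R4), $e_s^+=e_{s+1}$ for $s<R$. Iterating, and using \eqref{eq:digits} and \eqref{eq:RT}, we obtain
\[
\mu(E(y_1,\cdot)=1)\ge\sum_{s=1}^R\gamma_s2^{-s-1}-12\eta\ge\gamma-2^{-R}-12\eta\ge\gamma-108\eta.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mat}}

It remains to encode arrays by matrices in which all symbols are equally frequent. Let $m=|\Pi|^2|\Theta|^2$, and fix a bijection of sets between $\Z_m$ and $\Pi\times\Pi\times\Theta^2$. Given a matrix, write its labels as $a(z)=(\nu(z),\kappa(z),\lambda(z))$. There is a unique array with tags $\nu$ such that, for all $x\in X$ and $y\in Y$,
\begin{equation}\label{eq:code}
f(x,y)=\Bigl(\pi(x,y)+\kappa(x),\ \ \pi(y,x)+\kappa(y),\ \ \bigl(\theta(x,y),\theta(y,x)\bigr)+\lambda(x)+\lambda(y)\Bigr).
\end{equation}
Declare the matrix legal if this array is legal. The triple $(a(x),a(y),f(x,y))$ determines both tags and all entries of $(x,y)$ and $(y,x)$. Let $\Psi$ be the set of triples for which $y$ is a root and $E(y,x)=1$.

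The relations ``follows'' and ``has rank $s$'' occur only in the hypotheses of the rules. So each rule is a universal statement about the tags and entries of at most $N_0=2s_0+10$ elements, which need not be distinct. This proves (a).

For (b), an element of $\Omega$ is a random point together with independent uniform $\kappa\in\Pi$ and $\lambda\in\Theta^2$. Define $a$ and $f$ from the standard tags and entries by \eqref{eq:code}, and let the event be $E_1$. The resulting matrices are legal, their flagged rows lie in $E_1$, and $a$ is uniform. Fix a row $x$ of index $i$, put $n=\lfloor\log_2i\rfloor$, and let the column $y$ be random. In terms of the digits of $y$,
\[
\pi(x,y)=(\xi_{n+1}+1_{D_i},\ \xi_{n+2},\ \zeta_i+1_{E_{i+1}},\ \zeta_{i+1}).
\]
This is uniform, because $D_i$ depends only on $\xi_0,\dots,\xi_n$ and $E_{i+1}$ depends only on $\zeta_{i+1},\zeta_{i+2},\dots$. Given the point of $y$, the other two coordinates of \eqref{eq:code} are independent and uniform, thanks to $\kappa(y)$ and $\lambda(y)$. So $f(x,\cdot)$ is uniform, and by symmetry so is $f(\cdot,y)$.

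In (c) we may assume that $\eta<m$, as otherwise the bound is negative. Each value of the tag accounts for $m/|\Pi|$ labels, and each value of $\pi(z,\cdot)$ accounts for $m/|\Pi|$ symbols. So each value occurs with proportion at least $m/(|\Pi|(m+\eta))$, and the array is $(\eta/m)$-balanced. By Lemma~\ref{lem:array}, a proportion at least $\gamma-108\eta/m$ of the rows are flagged. Since $|X|\ge md$, the bound follows. \qed

\section{Proof of Theorem~\ref{gap}}

Suppose that the sizes of the even sets of $F$ have greatest common divisor $1$. As $\sigma(F)\le1/3$, it suffices to verify the hypothesis of Lemma~\ref{lem:abs} with $\alpha=1/3$. Let $G$ be a $(1/3)$-sample, so that $\delta_2(G)>|G|/3$. Write $x\sim y$ if $\bfu_x-\bfu_y\in L_F(G)$. This is an equivalence relation.

If $x,y\in N(ab)$, we can collapse $F$ onto $abx$ and then move a single vertex of $F$ from $x$ to $y$. Hence every neighbourhood lies in one equivalence class. Every vertex lies in a neighbourhood, so each class has more than $|G|/3$ vertices. If there is only one class, we are done. Otherwise there are exactly two, say $A$ and $B$. Each has fewer than $2|G|/3$ vertices, so any two neighbourhoods in the same class intersect.

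Let $x\sim x'$ and $w\notin\{x,x'\}$, and take $y\in N(xw)$ and $y'\in N(x'w)$. The sets $N(yw)\ni x$ and $N(y'w)\ni x'$ lie in the same class, so they share a vertex $z$. Then $y,y'\in N(zw)$, and thus $y\sim y'$. It follows that the class containing the neighbourhood of a pair depends only on the classes of its two vertices.

Some edge meets both classes, and by symmetry we may assume that it has two vertices in $B$. Then every pair meeting both classes has its neighbourhood in $B$. Consequently every pair inside $A$ has its neighbourhood in $A$. Choose an edge $a_1a_2a_3$ inside $A$, and then choose
\[
b_1\in B,\qquad b_2\in N(b_1a_3),\qquad b_3\in N(a_1b_2)\cap N(b_1a_2).
\]
All the $b_i$ lie in $B$, and $a_1b_2b_3$, $b_1a_2b_3$ and $b_1b_2a_3$ are edges.

Given an even set $S$, send each vertex in the $i$th class of $F$ to $b_i$ if it lies in $S$, and to $a_i$ otherwise. This is a homomorphism. Comparing it with the one for $S=\emptyset$, we get $|S|(\bfu_{b_1}-\bfu_{a_1})\in L_F(G)$. The numbers $|S|$ have greatest common divisor $1$, so $a_1\sim b_1$, a contradiction. \qed

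\section{Concluding Remarks}

Our constant $c$ is very small, and we have not tried to optimize it. Theorem~\ref{gap} shows that it cannot exceed $1/3$. It would be interesting to know how far below $1/3$ the thresholds of $3$-partite $3$-graphs remain discrete.

The $k$-graphs in Theorem~\ref{main} have pairs of edges that share $k-1$ vertices. Loose cycles such as $C_6^3$ are \emph{linear}, meaning that any two edges share at most one vertex, and a general formula may still exist in that case.

\begin{problem}
Is there an algorithm that determines $t_{k-1}(n,F)$ asymptotically for every linear $k$-partite $k$-graph $F$?
\end{problem}

Our obstruction is a parity condition, and by Theorem~\ref{thm:My} it does not prevent almost perfect tilings once $\sigma(F)<\alpha$. This leaves the corresponding question about space barriers open.

\begin{problem}
Does Corollary~\ref{undec} remain true for tilings that cover all but $o(n)$ vertices?
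\end{problem}

Finally, Corollary~\ref{undec} concerns the exact value of the leading coefficient. It does not rule out an algorithm that approximates this coefficient to any given accuracy.

\begin{thebibliography}{99}

\bibitem{Be} R.~Berger. The undecidability of the domino problem. \emph{Mem. Amer. Math. Soc.}, 66, 1966.

\bibitem{BEL} S.~A. Burr, P.~Erd\H os, and L.~Lov\'asz. On graphs of Ramsey type. \emph{Ars Combin.}, 1:167--190, 1976.

\bibitem{CKM} J.~W. Cooper, D.~Kr\'al', and T.~L. Martins. Finitely forcible graph limits are universal. \emph{Adv. Math.}, 340:819--854, 2018.

\bibitem{Er} P.~Erd\H os. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 2:183--190, 1964.

\bibitem{ES} P.~Erd\H os and M.~Simonovits. Supersaturated graphs and hypergraphs. \emph{Combinatorica}, 3:181--192, 1983.

\bibitem{GPRS} J.~Gao, O.~Pikhurko, M.~Rong, and S.~Sun. Rational codegree Tur\'an density of hypergraphs. arXiv:2601.00758.

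\bibitem{GH} W.~Gao and J.~Han. Minimum codegree threshold for $C_6^3$-factors in $3$-uniform hypergraphs. \emph{Combin. Probab. Comput.}, 26:536--559, 2017.

\bibitem{GHZ} W.~Gao, J.~Han, and Y.~Zhao. Codegree conditions for tiling complete $k$-partite $k$-graphs and loose cycles. \emph{Combin. Probab. Comput.}, 28:840--870, 2019.

\bibitem{HaSz} A.~Hajnal and E.~Szemer\'edi. Proof of a conjecture of P.~Erd\H os. In \emph{Combinatorial theory and its applications, II}, pages 601--623. North-Holland, 1970.

\bibitem{Han} J.~Han. Decision problem for perfect matchings in dense $k$-uniform hypergraphs. \emph{Trans. Amer. Math. Soc.}, 369:5197--5218, 2017.

\bibitem{HZZ} J.~Han, C.~Zang, and Y.~Zhao. Minimum vertex degree thresholds for tiling complete $3$-partite $3$-graphs. \emph{J. Combin. Theory Ser. A}, 149:115--147, 2017.

\bibitem{HN} H.~Hatami and S.~Norine. Undecidability of linear inequalities in graph homomorphism densities. \emph{J. Amer. Math. Soc.}, 24:547--565, 2011.

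\bibitem{KM} P.~Keevash and R.~Mycroft. A geometric theory for hypergraph matching. \emph{Mem. Amer. Math. Soc.}, 233, 2015.

\bibitem{KO} D.~K\"uhn and D.~Osthus. The minimum degree threshold for perfect graph packings. \emph{Combinatorica}, 29:65--107, 2009.

\bibitem{La} R.~Lang. Tiling dense hypergraphs. arXiv:2308.12281.

\bibitem{LL} H.~Li and X.~Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295.

\bibitem{LM} A.~Lo and K.~Markstr\"om. $F$-factors in hypergraphs via absorption. \emph{Graphs Combin.}, 31:679--712, 2015.

\bibitem{MZ} D.~Mubayi and Y.~Zhao. Co-degree density of hypergraphs. \emph{J. Combin. Theory Ser. A}, 114:1118--1132, 2007.

\bibitem{My} R.~Mycroft. Packing $k$-partite $k$-uniform hypergraphs. \emph{J. Combin. Theory Ser. A}, 138:60--132, 2016.

\bibitem{RRS06} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi. A Dirac-type theorem for $3$-uniform hypergraphs. \emph{Combin. Probab. Comput.}, 15:229--251, 2006.

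\bibitem{RRS09} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi. Perfect matchings in large uniform hypergraphs with large minimum collective degree. \emph{J. Combin. Theory Ser. A}, 116:613--636, 2009.

\bibitem{XY} Y.~Xiao and H.~Yang. Prescribed number fields in single degree Tur\'an spectra. arXiv:2611.41011.

\end{thebibliography}

\end{document}
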